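\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{algo}[thm]{Algorithm}
\theoremstyle{definition}
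\newtheorem{test}[thm]{Test}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Computing $\ell$-adic monodromy groups]{Computing $\ell$-adic monodromy groups of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective variety over a number field of fixed degree, with good reduction and no ramification outside $N$, we show that the semisimplified Galois action on its cohomology has maximal image at some prime $\ell \ll (\log\log N)^{34}$. We give a deterministic algorithm that finds such a prime and computes the connected $\ell$-adic monodromy group with its representation. When the dimension and Betti numbers are fixed, it reads only the Frobenius polynomials at primes of norm $(\log N)^{O(1)}$ and runs in polynomial time. No conjecture is assumed. The main tools are the zero-free half-plane of Cureton and Thorner, a double count that carries the distribution of Frobenius tori from large primes down to small ones, and the Weyl integration formula.
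\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$ and let $Y/K$ be a smooth projective variety. Fix $w\ge1$ such that the $w$th Betti number $n$ of $Y$ is nonzero. For each prime $\ell$, let
\[ \rho_\ell\colon \Gal(\overline K/K)\to \GL_n(\Q_\ell) \]
be the semisimplified dual of $H^w(Y_{\overline K},\Q_\ell)$. The \defi{connected monodromy group} $G_\ell$ is the identity component of the Zariski closure of the image of $\rho_\ell$. It is reductive, and we write $\Gamma_\ell$ for the part of the image that lies in it. Let $N\ge3$ be divisible by the primes of bad reduction and by the primes that ramify in $K$. For $\p\nmid N\ell$, the characteristic polynomial $P_\p$ of $\rho_\ell(\Frob_\p)$ has integer coefficients and is independent of $\ell$. We use only the formal properties of $(\rho_\ell)$ listed in Section~\ref{S:notation}, and we call any family that has them a \defi{compatible system} of rank $n$, weight $w$ and level $N$.

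We say that $\ell$ is \defi{maximal} if $G_\ell$ has a split reductive model $\cG$ over $\Z_\ell$ such that $\Gamma_\ell$ is the preimage in $\cG(\Z_\ell)$ of a subgroup of $\cG(\F_\ell)$ containing the image of $\cG^{\scn}(\F_\ell)$. Here $\cG^{\scn}$ is the simply connected cover of the derived group.

Serre \cite{SerreRibet} proved that the formal character of $G_\ell$ is independent of $\ell$. Larsen and Pink \cite{LP} described the Weyl group of $G_\ell$ for a set of primes of density one, and Larsen \cite{Larsen} showed that for such a set of primes $\Gamma_\ell$ is hyperspecial up to center and isogeny. These theorems give no bound for the first prime to which they apply, and they do not say how to compute $G_\ell$.

The obstacle is to know when to stop. Frobenius elements give lower bounds for $G_\ell$, while upper bounds have usually come from algebraic cycles. For instance, the algorithm of Poonen, Testa and van Luijk \cite{PTvL} for N\'eron--Severi groups terminates if the Tate conjecture holds, with no bound on its running time. For abelian varieties satisfying the Mumford--Tate conjecture, Zywina \cite{ZywinaMon} recovers the root datum from two sufficiently general Frobenius polynomials. His algorithm is probabilistic, because the rank and the order of the Weyl group are not known in advance. To our knowledge, for a general variety no unconditional algorithm was known to compute $G_\ell$ for even one prime $\ell$.

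We give such an algorithm, in two stages.

\begin{thm}\label{T:main}
Let $(\rho_\ell)$ be a compatible system of rank $n$, weight $w$ and level $N$ over a number field of degree $d$. There is a constant $C$, depending only on $n$, $w$ and $d$, with the following properties.
\begin{enumerate}[\upshape (1)]
\item\label{main1} Algorithm~\ref{A:prime} returns a maximal prime $\ell\le C(\log\log N)^{34}$. Among all primes $\ell'$ for which $G_{\ell'}$ is split, $\dim G_{\ell'}$ is largest at $\ell'=\ell$.
\item\label{main2} For this prime, Algorithm~\ref{A:roots} returns the root datum of $G_\ell$ and the weights of its representation on $\Q_\ell^n$.
\end{enumerate}
Both algorithms are deterministic, use only the $P_\p$ with $\p$ of norm at most $C(\log N)^C$, and take at most $C(\log N)^C$ steps.
\end{thm}

Since $G_\ell$ is split, the output determines it up to conjugacy in $\GL_n$. Counting points gives the following form of the theorem. A \defi{Tate class} is a vector fixed by an open subgroup of the Galois group.

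\begin{thm}\label{T:varieties}
Fix $M$ and $D$. Suppose that a smooth variety $Y\subset\mathbb P^M_\Q$ is given by at most $D$ forms of degree at most $D$ with integer coefficients. In deterministic time polynomial in the bit length of the coefficients, one can compute:
\begin{enumerate}[\upshape (1)]
\item\label{var1} for each $w$, a maximal prime $\ell$ and the group $G_\ell$ with its representation;
\item\label{var2} for $w=2j$ and this $\ell$, the dimension of the space of Tate classes in the semisimplification of $H^{2j}(Y_{\overline\Q},\Q_\ell(j))$;
\item\label{var3} the Picard number of $Y_{\overline\Q}$, provided that for every $\ell$ the representation $H^2(Y_{\overline\Q},\Q_\ell)$ is semisimple and satisfies the Tate conjecture.
\end{enumerate}
\end{thm}

The hypothesis in \eqref{var3} holds for abelian varieties and products of curves \cite{Faltings83}, and for hyperk\"ahler varieties with $b_2>3$ \cite{Andre}.

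For abelian varieties, Lombardo \cite{Lombardo} and Zywina \cite{ZywinaOpen} have proved open image theorems with bounds that involve the Faltings height. Bounds in terms of the conductor alone are harder to obtain. For genus $2$ Jacobians over $\Q$ with geometric endomorphism ring $\Z$, Banwait, Brumer, Kim, Klagsbrun, Mayle, Srinivasan and Vogt \cite[Section 3.3]{BBKKMSV} show under GRH that the least surjective prime is $O(N^{1/2+\epsilon})$, where $N$ is the conductor. Their proof uses Serre's modularity conjecture. Our method gives a doubly logarithmic bound in every dimension.

\begin{thm}\label{T:abelian}
Let $A/K$ be a principally polarized abelian variety of dimension $g$ whose monodromy group is $\GSp_{2g}$ at some prime, and let $N$ be as above. There is a constant $C=C(g,d)$ such that the image of Galois on $T_\ell A$ contains $\Sp_{2g}(\Z_\ell)$ for some $\ell\le C(\log\log N)^{34}$, and $A$ has good, absolutely simple reduction at some prime of norm at most $C(\log N)^C$.
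\end{thm}

The difficulty is already visible for $\GSp_4$. A Zariski dense image might be congruent, modulo a very large integer, to a subgroup of $\GL_2\times_{\Gm}\GL_2$. These two groups share a maximal torus, so no polynomial identity in the coefficients of $P_\p$ separates them. They differ in how $P_\p$ factors.

We study the factorization of $P_\p$ modulo $\ell$ as a function of both $\p$ and $\ell$. For fixed $\ell$, it is governed by the Chebotarev theorem for $\rho_\ell$ modulo $\ell$. For fixed $\p$, it is governed by the Chebotarev theorem for the splitting field of $P_\p$. If $\p$ has norm at most $y$ and $\ell$ is at most a small power of $y$, then both statements hold with a power saving, by the theorem of Cureton and Thorner \cite{CT}. Comparing them shows that the statistics at $y$ are close to those at $y^2$. The errors are summable along $y,y^2,y^4,\dots$. Hence the limiting statistics are already visible at $y=(\log N)^{O(1)}$.

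Two other ideas in the proof have earlier sources. The use of Frobenius tori of many types to force a hyperspecial image is due to Larsen and Pink \cite{LP} and Larsen \cite{Larsen}. The use of one prime with large image to supply Frobenius elements that constrain other primes appears in \cite{LV} and \cite{BBKKMSV}.

\begin{rem}
The algorithm chooses $\ell$. We do not compute $G_\ell$ for a prescribed prime, although over an algebraically closed field the answer is expected to be independent of $\ell$. We also do not bound the largest prime with small image. Our constants are far too large for practical use.
\end{rem}

\subsection*{Outline of this paper}
Section~\ref{S:prelim} collects facts about Frobenius tori, Weyl groups and the Chebotarev theorem. In Section~\ref{S:prime} we give a criterion for maximality, carry out the double count, and prove Theorem~\ref{T:main}\eqref{main1}. In Section~\ref{S:roots} we read off the roots from the $\ell$-adic distribution of the $P_\p$ and prove Theorem~\ref{T:main}\eqref{main2}. Section~\ref{S:apps} deduces Theorems~\ref{T:varieties} and~\ref{T:abelian}.

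\section{Preliminaries}\label{S:prelim}

\subsection{Notation}\label{S:notation}
Write $q_\p$ for the norm of a prime $\p$ of $K$. A compatible system of rank $n\geq 1$, weight $w\ge1$ and level $N\ge3$ is a family of continuous semisimple representations $\rho_\ell\colon\Gal(\overline K/K)\to\GL_n(\Q_\ell)$, one for each prime $\ell$, with these properties.
\begin{enumerate}[\upshape (i)]
\item Every prime that ramifies in $K$ divides $N$.
\item For each $\p\nmid N$ there is a monic $P_\p\in\Z[x]$ whose complex roots have absolute value $q_\p^{w/2}$. If also $\p\nmid\ell$, then $\rho_\ell$ is unramified at $\p$ and $\rho_\ell(\Frob_\p)$ has characteristic polynomial $P_\p$.
\item At each place above $\ell$, the representation $\rho_\ell$ is Hodge--Tate with weights in $[0,w]$. The cyclotomic character $\cyc$ has weight $1$.
\end{enumerate}
The representations in the introduction have these properties by \cite{Deligne} and \cite{Faltings89}. Replacing $N$ by $3N$, we assume that $3\mid N$.

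All constants, implied constants and uses of the word \emph{bounded} depend only on $n$, $w$ and $d$. We write $\ell_0$ for a sufficiently large constant of this kind.

By Serre's results \cite{SerreRibet} (see also \cite[Propositions 6.12 and 6.14]{LP}), there are a finite Galois extension $K^\circ/K$ and a subtorus $T\subset\Gm^n$ over $\Z$ with the following properties for every $\ell$. The preimage of $G_\ell(\Q_\ell)$ under $\rho_\ell$ is $\Gal(\overline K/K^\circ)$, and the maximal tori of $G_\ell$ are conjugate to $T$ in $\GL_n(\overline\Q_\ell)$. By (iii) and Bogomolov's theorem \cite{Bogomolov}, the group $\Gamma_\ell$ is open in $G_\ell(\Q_\ell)$.

If the eigenvalues of an invertible matrix generate a torsion-free group, then the Zariski closure of its powers is connected. This applies to the matrices in $\GL_n(\Z_3)$ that are congruent to $1$ modulo $3$. Hence $[K^\circ:K]\le3^{n^2}$, and $K^\circ$ is unramified outside $N$. Let $\cP$ be the set of primes $\p\nmid N$ that split completely in $K^\circ$, and let $\cP(y)$ consist of those with $q_\p\le y$.

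Let $X$ be the character group of $T$, let $r$ be its rank, and let $\chi_1,\dots,\chi_n\in X$ be the coordinate characters, which we call the \defi{weights}. Let $\Pi$ be the group of automorphisms of $X$ that preserve the multiset of weights. It has order at most $n!$, and it acts on $T$ by the rule $(\gamma\lambda)(\gamma t)=\lambda(t)$. The character group of any maximal torus of $G_\ell$ can be identified with $X$ so that the weights match, uniquely up to $\Pi$. The Weyl group then lies in $\Pi$, and the roots are among the differences $\chi_i-\chi_j$. We write $\Phi_\ell$ for the set of roots.

\subsection{Frobenius tori}
For $\p\nmid N$, list the roots of $P_\p$ as $a_\p=(a_1,\dots,a_n)$ and put
\[ R_\p=\{m\in\Z^n : a_1^{m_1}\cdots a_n^{m_n}=1\}. \]
If $\p\in\cP$, we choose the order so that $a_\p\in T(\overline\Q)$. We call $\p$ \defi{generic} if, for some order, $a_\p$ generates a Zariski dense subgroup of $T$. The next lemma is due to Serre \cite{SerreRibet}. We include the proof because we need its uniformity.

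\begin{lem}\label{L:tori}\hfill
\begin{enumerate}[\upshape (i)]
\item The lattices $R_\p$ lie in a finite $S_n$-stable set $\cR$ that depends only on $n,w,d$.
\item If $\Z^n/R_\p$ is torsion-free, then $\p\in\cP$. In that case its rank is at most $r$, with equality exactly when $\p$ is generic.
\item The generic primes have relative density one in $\cP$. In particular, the relation lattice $\ker(\Z^n\to X)$ of $T$ lies in $\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E_\p$ be the splitting field of $P_\p$ over $\Q$, and let $p$ be the residue characteristic of $\p$. The $a_i$ are units away from $p$, and a monomial in them has the same absolute value at every infinite place. By the product formula, a monomial is therefore a root of unity exactly when it is a unit at each place $v\mid p$ of $E_\p$. The numbers $v(a_i)/v(q_\p)$ lie in $[0,w]$ and have denominator at most $d\cdot n!$. This leaves finitely many choices for the saturation of $R_\p$. The index of $R_\p$ in its saturation is at most the number of roots of unity in $E_\p$, which is bounded. This proves (i).

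In (ii), the Zariski closure of the powers of $\rho_\ell(\Frob_\p)$ is connected, so it lies in $G_\ell$. Its maximal torus has character group $\Z^n/R_\p$, which gives the remaining claims. By (i), the Frobenius elements of the nongeneric primes of $\cP$ lie in a proper Zariski closed subset of $G_\ell$ that is stable under conjugation. This subset has measure zero in $\Gamma_\ell$, so (iii) follows from the Chebotarev theorem.
\end{proof}

\subsection{The type of a Frobenius polynomial}
By Jordan's theorem, there is a constant $J$ such that every subgroup of $\GL_{n^2}(\F_\ell)$ of order prime to $\ell$ has a normal abelian subgroup of index at most $J$. Fix a basis of each lattice in $\cR$. Let $\Omega$ be the smallest $\Pi$-stable subset of $X$ that contains the nonzero elements among the following:
\begin{enumerate}[\upshape (a)]
\item the images in $X$ of the chosen basis vectors;
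\item the characters $\lambda$ and $J!\,\lambda$, where $\lambda=(\chi_i-\chi_j)-(\chi_{i'}-\chi_{j'})$.
\end{enumerate}
By Lemma~\ref{L:tori}(iii), there are boundedly many possibilities for $(T,\Omega)$.

A point $t$ of $T$ over a field is \defi{regular} if $\lambda(t)\ne1$ for all $\lambda\in\Omega$. A monic polynomial of degree $n$ is regular if its roots, in some order, form a regular point of $T$. By (a), the polynomial $P_\p$ is regular exactly when $\p$ is generic. By (b), distinct weights take distinct values at a regular point $t$. The roots of $G_\ell$ also take distinct values different from $1$, both at $t$ and at $t^{J!}$.

\begin{lem}\label{L:unique}
If $t$ is regular and $t'\in T$ is obtained from $t$ by permuting coordinates, then $t'=\gamma t$ for a unique $\gamma\in\Pi$.
\end{lem}

\begin{proof}
Write $t'=\sigma t$ with $\sigma\in S_n$, so that $t\in\sigma^{-1}T$. The relation lattice of $\sigma^{-1}T$ lies in $\cR$. Its basis vectors are trivial on $t$, so they vanish in $X$ by (a). Thus $\sigma T=T$, and $\sigma$ induces an element of $\Pi$. Uniqueness holds because $t$ separates the distinct weights.
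\end{proof}

Let $P$ be a regular polynomial over a perfect field $k$, with roots forming the regular point $t$. By Lemma~\ref{L:unique}, the rule $\sigma(\lambda(t))=(\theta(\sigma)\lambda)(t)$ defines a homomorphism $\theta\colon\Gal(\overline k/k)\to\Pi$, which depends only on $P$ up to conjugacy. If $k=\F_\ell$, the \defi{type} of $P$ is the conjugacy class of the image of Frobenius. If $\p$ is generic, we obtain an embedding $\theta_\p\colon\Gal(E_\p/\Q)\to\Pi$. For $\p\in\cP$, let $\tau(\p,\ell)$ be the type of $P_\p$ modulo $\ell$. It is defined only when that reduction is regular.

\begin{lem}\label{L:type}
Let $\p\in\cP$. If $\p$ is not generic, then $\tau(\p,\ell)$ is never defined. If $\p$ is generic, there is an integer $2\le D_\p\le q_\p^{O(1)}$ such that $\tau(\p,\ell)$ is defined exactly when $\ell\nmid D_\p$. For such $\ell$ we have $\p\nmid\ell$, the field $E_\p$ is unramified at $\ell$, and $\tau(\p,\ell)$ is the class of $\theta_\p(\Frob_\ell)$.
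\end{lem}

\begin{proof}
If $\p\mid\ell$, then $\ell\mid P_\p(0)$ and the reduction is not regular. Otherwise, by Lemma~\ref{L:unique}, it is regular exactly when $a_\p$ reduces to a regular point modulo a prime above $\ell$. This forces $\p$ to be generic. For generic $\p$, the product $\prod_{\lambda\in\Omega}(\lambda(a_\p)-1)$ is rational, nonzero and integral away from $\p$. Multiplying its absolute value by a suitable bounded power of $q_\p$ gives $D_\p$. For $\ell\nmid D_\p$, the decomposition group acts on $a_\p$ and on its reduction through the same elements of $\Pi$, by the uniqueness in Lemma~\ref{L:unique}.
\end{proof}

If $\p\nmid\ell$ is generic, then the semisimple part of $\rho_\ell(\Frob_\p)$ is regular in $G_\ell$. So $\rho_\ell(\Frob_\p)$ is semisimple, and the Zariski closure of its powers is a maximal torus of $G_\ell$. The group $\Gal(\overline\Q_\ell/\Q_\ell)$ acts on the characters of this torus through $\theta_\p$.

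\subsection{Eigenvalues in Weyl groups}
For a nonempty set $\cC$ of conjugacy classes of $\Pi$, define
\[ \beta(\cC)=\sum_{e\ge1}\varphi(e)\max_{\gamma}\,\dim\ker(\gamma-\zeta_e\mid X\otimes\mathbb C). \]
Here $\gamma$ runs over the classes in $\cC$, and $\zeta_e$ is a primitive $e$th root of unity. Define $\beta(W)$ in the same way for a Weyl group $W$ acting on a lattice of rank $r$. Let $\Phi$ be its root system and $d_1,\dots,d_r$ its invariant degrees. By Springer's theorem \cite[Theorem 3.4]{Springer}, the largest $\zeta_e$-eigenspace of an element of $W$ has dimension $\#\{i: e\mid d_i\}$. Therefore
\begin{equation}\label{E:springer}
\beta(W)=\sum_i\sum_{e\mid d_i}\varphi(e)=\sum_i d_i=r+\tfrac12|\Phi|.
\end{equation}

\begin{lem}\label{L:beta}
Let $H$ be a connected linear algebraic group over a perfect field, with a split maximal torus of dimension $r$. Suppose that for each $c\in\cC$ there is a maximal torus of $H$ on whose characters some Galois element acts with the characteristic polynomial of $c$. Then $\beta(\cC)\le r+\frac12|\Phi_H|$, where $\Phi_H$ is the root system of the reductive quotient of $H$.
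\end{lem}

\begin{proof}
Every maximal torus is geometrically conjugate to the split one. So the Galois group acts on its characters through the Weyl group, and \eqref{E:springer} applies.
\end{proof}

\subsection{The Chebotarev theorem with a power saving}
The first assertion below is \cite[Theorem 1.1]{CT}, which extends the zero-free half-plane of \cite{OpenAI} to all number fields; see also \cite{Liu}. The second follows from the first by \cite[Theorem 1.1]{FSW}.

\begin{thm}[Cureton--Thorner, Frei--Sofos--Widmer]\label{T:cheb}
The Dedekind zeta function of a number field has no zeros with $\operatorname{Re}s>31/32$. Let $E/k$ be a Galois extension of number fields with group $H$, and let $c\subset H$ be a conjugacy class. For $x\ge2$, the number of unramified primes of $k$ with norm at most $x$ and Frobenius in $c$ is
\[ \frac{|c|}{|H|}\Li(x)+O\bigl(x^{31/32}(\log|\Delta_E|+[E:\Q]\log x)\bigr), \]
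with an absolute implied constant.
\end{thm}

Put $\delta=1/33$. Suppose that $k$ is $\Q$ or $K$, that $[E:k]=m$, and that $E/\Q$ is unramified outside an integer $Q\ge2$. Then $\log|\Delta_E|\ll m^2\log Q$ by \cite[Section 1.3]{SerreCheb}. Summing over classes, we obtain
\begin{equation}\label{E:cheb}
\sum_{q_\p\le x,\ \p\nmid Q}f(\Frob_\p)=\bar f\,\Li(x)+O(m^3x^{1-\delta}\log Q)
\end{equation}
for every class function $f\colon H\to[0,1]$ with mean $\bar f$.

\section{Finding a small maximal prime}\label{S:prime}

This section proves Theorem~\ref{T:main}\eqref{main1}. The constants $C_1$ and $C_2$ below are supplied by Proposition~\ref{P:small}.

\begin{algo}\label{A:prime}
Given $N$ and the polynomials $P_\p$ for $q_\p\le C_1(\log N)^{C_1}$, compute $T$ and a prime $\ell$ as follows.
\begin{enumerate}[\upshape (1)]
\item Compute the lattices $R_\p$. Among those with $\Z^n/R_\p$ torsion-free, choose one for which this quotient has the largest rank. Take it as the relation lattice of $T$. Compute $\Pi$ and $\Omega$, and mark the generic primes.
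\item For each prime $\ell$ with $\ell_0<\ell\le C_2(\log\log N)^{34}$, compute the set $\cC_\ell$ of types $\tau(\p,\ell)$ of the marked primes.
\item Among the $\ell$ for which $\cC_\ell$ contains the identity class, return one that maximizes $\beta(\cC_\ell)$.
\end{enumerate}
\end{algo}

\subsection{A criterion for maximality}

\begin{prop}\label{P:criterion}
Let $\ell>\ell_0$. Let $\cC$ be a set of classes of the form $\tau(\p,\ell)$ that contains the identity class. Then $G_\ell$ is split and $\beta(\cC)\le r+\frac12|\Phi_\ell|$. If equality holds, then $\ell$ is maximal.
\end{prop}

\begin{proof}
For each $c\in\cC$, choose $\p$ with $\tau(\p,\ell)=c$. Put $g_c=\rho_\ell(\Frob_\p)$, and let $T_c$ be the maximal torus of $G_\ell$ containing it. By Lemma~\ref{L:type}, the torus $T_c$ is unramified and Frobenius acts on its characters by an element of $c$. In particular $T_1$ is split, and the inequality is Lemma~\ref{L:beta}. Assume from now on that equality holds.

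\smallskip
\emph{Step 1: the model.} The compact group $\Gamma_\ell$ fixes a point $x$ of the reduced Bruhat--Tits building of $G_\ell$. Pass to an unramified extension that splits all the $T_c$. No root is congruent to $1$ at $g_c$, so the fixed points of $g_c$ form the apartment of $T_c$ \cite[3.6.1]{Tits}. Thus $x$ lies in all these apartments.

Let $\cG$ be the parahoric group scheme over $\Z_\ell$ attached to $x$. Each $T_c$ extends to a torus of $\cG$, and so gives a maximal torus $\overline T_c$ of the special fiber $\overline G$, with the same Galois action on characters. By Lemma~\ref{L:beta}, the reductive quotient of $\overline G$ has at least $|\Phi_\ell|$ roots. Comparing dimensions shows that $\cG$ is reductive, and it is split. By the Cartan decomposition, the stabilizer of $x$ is the product of $\cG(\Z_\ell)$ and the center of $G_\ell(\Q_\ell)$. As $\Gamma_\ell$ is compact, it lies in $\cG(\Z_\ell)$.

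Lemma~\ref{L:beta} also applies to the connected subgroup of $\overline G$ generated by the $\overline T_c$. The same comparison of dimensions shows that
\begin{equation}\label{E:generate}
\text{the tori $\overline T_c$ generate $\overline G$.}
\end{equation}

\emph{Step 2: the semisimple part.} Let $\Delta$ be the image of $\Gamma_\ell$ in $\overline G^{\ad}(\F_\ell)$, which we view inside $\GL_{n^2}(\F_\ell)$ through the adjoint representation. Let $\mathfrak s\subset\operatorname{Lie}\overline G^{\ad}$ be the span of the logarithms of the unipotent elements of $\Delta$. It is stable under each $g_c$. Modulo $\ell$, the roots take distinct values different from $1$ at $g_c$, so $\mathfrak s$ is stable under $\overline T_c$. By \eqref{E:generate}, it is stable under $\overline G$. Since $\ell$ is large, $\mathfrak s$ is the Lie algebra of a product of simple factors of $\overline G^{\ad}$.

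Suppose that a simple factor $H$ is missing from this product. Then the image of $\Delta$ in $H(\F_\ell)$ has order prime to $\ell$. By Jordan's theorem, the images of the elements $g_c^{J!}$ commute. The element $g_c^{J!}$ still separates the roots, so its centralizer in $H$ is the image of $\overline T_c$. Hence all the $\overline T_c$ have the same image in $H$, contrary to \eqref{E:generate}. Thus $\mathfrak s=\operatorname{Lie}\overline G^{\ad}$.

Let $S$ be the algebraic group generated by the one-parameter groups $\exp(z\log u)$ for unipotent $u\in\Delta$. We have shown that $S=\overline G^{\ad}$. Nori's theorem \cite[Theorem B]{Nori} says that, for $\ell$ large in terms of $n$, the unipotent elements of $\Delta$ and of $S(\F_\ell)$ generate the same group. So $\Delta$ contains the image of $\cG^{\scn}(\F_\ell)$.

Commutators of elements of $\Gamma_\ell$ lift canonically to $\cG^{\scn}(\Z_\ell)$. The closed subgroup generated by these lifts surjects onto the perfect group $\cG^{\scn}(\F_\ell)$. For $\ell>5$, such a subgroup is all of $\cG^{\scn}(\Z_\ell)$ \cite[Theorem 1.3]{Vasiu}. Hence $\Gamma_\ell$ contains the image of $\cG^{\scn}(\Z_\ell)$.

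\smallskip
\emph{Step 3: the abelian part.} Let $\cG^{\ab}$ be the quotient of $\cG$ by its derived group. It is a split torus. At a place $v\mid\ell$ of $K^\circ$, the map $\Gal(\overline K/K^\circ)\to\cG^{\ab}(\Z_\ell)$ is Hodge--Tate. By Tate's theorem \cite[Chapter III, Appendix]{SerreAbelian}, it agrees on an open subgroup of inertia with $h_v\circ\cyc$ for some cocharacter $h_v$. The two maps agree on all of wild inertia, because $\cG^{\ab}(\Z_\ell)$ has no $\ell$-torsion.

A character of $\cG^{\ab}$ that kills every $h_v$ gives a Galois character that is finite on every inertia group. That character is finite by class field theory, so the original one is trivial by Zariski density. Thus the $h_v$ span a sublattice of finite index in the cocharacter lattice. Each $h_v$ is the image of a cocharacter of $T$ with coordinates in $[0,w]$. The index is therefore bounded, and so is prime to $\ell$. Since $\ell>[K^\circ:\Q]$, the character $\cyc$ maps wild inertia onto $1+\ell\Z_\ell$. It follows that the image of $\Gamma_\ell$ contains the pro-$\ell$ part of $\cG^{\ab}(\Z_\ell)$.

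The quotient of $\cG(\Z_\ell)$ by the image of $\cG^{\scn}(\Z_\ell)$ is abelian, and it maps to $\cG^{\ab}(\Z_\ell)$ with finite kernel of order prime to $\ell$. So $\Gamma_\ell$ contains every pro-$\ell$ subgroup of $\cG(\Z_\ell)$, and in particular the kernel of reduction. Together with Step 2, this says that $\ell$ is maximal.
\end{proof}

\subsection{Existence of witnesses}
The group $G_\ell$ is split whenever $\ell\nmid D_\p$ splits completely in $E_\p$ for some generic $\p$. We may therefore choose a prime $\ell_1$ with $G_{\ell_1}$ split and with
\[ b=r+\tfrac12|\Phi_{\ell_1}| \]
as large as possible. We have no control over the size of $\ell_1$. Let $\cC=\{c_1,\dots,c_s\}$ be the set of classes of $\Pi$ that meet the Weyl group of $G_{\ell_1}$. It contains the identity class, and $\beta(\cC)=b$ by \eqref{E:springer}.

A tuple $\bp=(\p_1,\dots,\p_s)\in\cP^s$ is a \defi{witness} for $\ell$ if $\tau(\p_i,\ell)=c_i$ for all $i$. Put $I(\bp,\ell)=1$ in this case, and $I(\bp,\ell)=0$ otherwise. If $\ell>\ell_0$ has a witness, then Proposition~\ref{P:criterion} gives
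\[ b=\beta(\cC)\le r+\tfrac12|\Phi_\ell|\le b, \]
so $\ell$ is maximal.

We consider the density of $I$ in each variable. Let $\nu(\bp)$ be the density of the primes $\ell$ for which $\bp$ is a witness. By Lemma~\ref{L:type}, it is zero unless all the $\p_i$ are generic. If they are, it is the proportion of $\sigma\in\Gal(E_{\p_1}\cdots E_{\p_s}/\Q)$ such that $\theta_{\p_i}(\sigma)\in c_i$ for all $i$. In particular,
\begin{equation}\label{E:gap}
\nu(\bp)=0\quad\text{or}\quad\nu(\bp)\ge|\Pi|^{-s}.
\end{equation}
Let $\mu_i(\ell)$ be the proportion of elements of $\Gamma_\ell$ whose characteristic polynomial modulo $\ell$ is regular of type $c_i$, and put $\mu(\ell)=\prod_i\mu_i(\ell)$.

\begin{lem}\label{L:limit}
We have $\displaystyle\liminf_{L\to\infty}\ \avg_{\ell\le L}\mu(\ell)\ge(2|\Pi|^2)^{-s}$.
\end{lem}

\begin{proof}
Since $G_{\ell_1}$ is split, each element of its Weyl group is the Frobenius action on the characters of some unramified maximal torus. The elements of $\Gamma_{\ell_1}$ that are conjugate in $G_{\ell_1}(\Q_{\ell_1})$ to a regular element of such a torus form an open set. This set is nonempty because $\Gamma_{\ell_1}$ is open. By Lemma~\ref{L:tori}(iii), it contains the Frobenius of a generic prime. So there are generic primes $\p_i$ with $\theta_{\p_i}(\Frob_{\ell_1})\in c_i$ for all $i$. Fix such a tuple $\bp$. By \eqref{E:gap}, it is a witness for a set of primes of density at least $|\Pi|^{-s}$. It suffices to show that $\mu_i(\ell)\ge1/(2|\Pi|)$ for all but finitely many $\ell$ in this set.

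Such a prime is maximal once $\ell>\ell_0$. The image $\overline\Gamma$ of $\Gamma_\ell$ in $\overline G(\F_\ell)$ contains the commutator subgroup, so it is normal. Let $\overline T$ be the maximal torus containing the reduction of $\rho_\ell(\Frob_{\p_i})$, and put $Z=\overline\Gamma\cap\overline T(\F_\ell)$. For $\lambda\in\Omega$, the number $\lambda(a_{\p_i})$ is not a root of unity, so its order modulo primes above $\ell$ tends to infinity with $\ell$. For large $\ell$, each $\ker\lambda$ therefore has index at least $2|\Omega|$ in $Z$. So at least half of the elements of $Z$ are regular, and these have type $c_i$.

A regular element lies in only one maximal torus. The torus $\overline T$ has at least $|\overline G(\F_\ell)|/(|\Pi|\,|\overline T(\F_\ell)|)$ conjugates under $\overline G(\F_\ell)$. Hence the number of regular elements of type $c_i$ in $\overline\Gamma$ is at least
\[ \frac{|\overline G(\F_\ell)|}{2|\Pi|\,[\overline T(\F_\ell):Z]}\ \ge\ \frac{|\overline G(\F_\ell)|}{2|\Pi|\,[\overline G(\F_\ell):\overline\Gamma]}\ =\ \frac{|\overline\Gamma|}{2|\Pi|}.\qedhere \]
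\end{proof}

\subsection{Bounds on the smallest witness}
Lemma~\ref{L:limit} gives no information on the rate of convergence. Its lower bound, however, depends only on $n$, and this is all that the next argument needs.

\begin{prop}\label{P:small}
There are constants $C_1,C_2$ such that some prime $\ell$ with $\ell_0<\ell\le C_2(\log\log N)^{34}$ has a witness whose entries have norm at most $C_1(\log N)^{C_1}$.
\end{prop}

\begin{proof}
Put $y_0=C_1(\log N)^{C_1}$ with $C_1$ large. Let $y\ge y_0$ and $L\ge2$. By \eqref{E:cheb} for $K^\circ/K$, we have $|\cP(y)|\gg y/\log y$. Define
\[ \nu_y=\avg_{\bp\in\cP(y)^s}\nu(\bp),\qquad \mu_L=\avg_{\ell\le L}\mu(\ell). \]
We average $I(\bp,\ell)$ in two orders.

First fix $\bp\in\cP(y)^s$. If its entries are generic, then $E_{\p_1}\cdots E_{\p_s}$ has bounded degree and is unramified outside $\prod_iD_{\p_i}\le y^{O(1)}$. Lemma~\ref{L:type} and \eqref{E:cheb} give
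\begin{equation}\label{E:rows}
\avg_{\ell\le L}I(\bp,\ell)=\nu(\bp)+O(L^{-\delta}\log L\log y).
\end{equation}
This also holds if some entry is not generic, since then the average and $\nu(\bp)$ both vanish.

Now fix $\ell$. For $\p\nmid N\ell$, the condition that $\p\in\cP$ and $\tau(\p,\ell)=c_i$ depends only on the Frobenius class of $\p$ in the compositum of $K^\circ$ and the field cut out by $\rho_\ell$ modulo $\ell$. This field has degree at most $(3\ell)^{n^2}$ over $K$ and is unramified outside $N\ell$. We apply \eqref{E:cheb} to each entry of $\bp$ and multiply. With $e=3n^2+1$, this gives
\begin{equation}\label{E:columns}
\avg_{\bp\in\cP(y)^s}I(\bp,\ell)=\mu(\ell)+O(\ell^{e}y^{-\delta}\log y\log N).
\end{equation}

Averaging \eqref{E:rows} over $\bp$ and \eqref{E:columns} over $\ell$, we obtain
\begin{equation}\label{E:compare}
|\nu_y-\mu_L|\ll L^{-\delta}\log L\log y+L^ey^{-\delta}\log y\log N.
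\end{equation}
Set $L(y)=y^{\delta/2e}$ and $\eta=\delta^2/4e$. Apply \eqref{E:compare} to the two pairs $(y,L(y))$ and $(y^2,L(y))$. The result is
\[ |\nu_y-\mu_{L(y)}|+|\nu_{y^2}-\mu_{L(y)}|\ll y^{-\eta}\log N. \]
Now put $y_j=y_0^{2^j}$. We may assume that $y_0^\eta\ge2$, so that $\sum_jy_j^{-\eta}\le2y_0^{-\eta}$. Summing the last estimate along this sequence gives
\[ |\nu_{y_0}-\mu_{L(y_j)}|\ll y_0^{-\eta}\log N\qquad\text{uniformly in }j. \]
Letting $j\to\infty$ and using Lemma~\ref{L:limit}, we find that
\[ \nu_{y_0}\ge(2|\Pi|^2)^{-s}-O(y_0^{-\eta}\log N). \]
The right side is positive if $C_1$ is large enough.

By \eqref{E:gap}, some $\bp\in\cP(y_0)^s$ therefore has $\nu(\bp)\ge|\Pi|^{-s}$. For this tuple the error in \eqref{E:rows} is $O(L^{-1/34}\log\log N)$. Take $L=C_2(\log\log N)^{34}$ with $C_2$ large. Then $\bp$ is a witness for a proportion at least $\frac12|\Pi|^{-s}$ of the primes up to $L$, and one of these exceeds $\ell_0$.
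\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}\eqref{main1}]
By Proposition~\ref{P:small}, the input includes a generic prime. So Step (1) of Algorithm~\ref{A:prime} finds $T$, up to the order of the coordinates, by Lemma~\ref{L:tori}(ii). For every prime considered in Step (3), Proposition~\ref{P:criterion} gives
\[ \beta(\cC_\ell)\le r+\tfrac12|\Phi_\ell|\le b. \]
By Proposition~\ref{P:small}, one of these primes has $\cC\subset\cC_\ell$, and hence $\beta(\cC_\ell)=b$. Both inequalities are thus equalities for the prime that is returned. This prime is maximal, and $\dim G_\ell=2b-r$ is as large as possible for a split group.

Each $R_\p$ is found by testing the finitely many lattices of $\cR$ in a number field of bounded degree. Each type is found by a search in an extension of $\F_\ell$ of bounded degree. The total time is polynomial in $\log N$.
\end{proof}

\section{Recovering the root datum}\label{S:roots}

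Let $\ell>\ell_0$ be maximal, and write $\Gamma=\Gamma_\ell$. Identify a split maximal torus of $\cG$ with $T$, and let $\Phi\subset X$ be the set of roots. Fix a $\Pi$-invariant inner product on $X\otimes\mathbb R$. The roots then determine the coroots, so we only have to find the $\Pi$-orbit of $\Phi$.

The weights and the Weyl group are not enough for this. They agree for $\SO_{2m+1}$ on its standard representation and $\Sp_{2m}$ on the sum of its standard and trivial representations. We use the distribution of the $P_\p$ modulo a bounded power of $\ell$.

A \defi{candidate} is a set $\Psi$ of differences $\chi_i-\chi_j$ that is the set of roots of a reduced root datum on $X$ with Weyl group in $\Pi$. There are boundedly many candidates, and $\Phi$ is one of them.

\begin{algo}\label{A:roots}
Given $T$, $\ell$ and the polynomials $P_\p$ for $q_\p\le C_3(\ell\log N)^{C_3}$, where $C_3$ is a large constant, compute a root datum as follows.
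\begin{enumerate}[\upshape (1)]
\item List the candidates, and run Test~\ref{Test} on each of them.
\item Among those that pass, choose $\Psi$ so that the pair $(|\Psi|,|\Psi\cap2X|)$ is largest in lexicographic order.
\item Return the root datum of $\Psi$ and the weights $\chi_1,\dots,\chi_n$.
\end{enumerate}
\end{algo}

\subsection{The density of split Frobenius elements}
Fix $k\ge1$, and let $t\in T(\Z_\ell)$ satisfy
\begin{equation}\label{E:separated}
\lambda(t)\not\equiv1\pmod{\ell^k}\qquad\text{for all }\lambda\in\Omega.
\end{equation}
A monic polynomial $P\in\Z_\ell[x]$ of degree $n$ is \defi{close to $t$} if its roots in $\overline\Q_\ell$, in some order, are congruent to the coordinates of $t$ modulo $\ell^k$.

This condition depends only on $P$ modulo $\ell^{nk+1}$. Indeed, the number of roots congruent to $a$ modulo $\ell^k$ is found by dividing $P(a+\ell^kx)$ by its content and taking the degree modulo $\ell$, and the content divides $\ell^{nk}$.

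\begin{lem}\label{L:density}
The density of the generic primes $\p$ for which $P_\p$ is close to $t$ is
\[ m(t)=\kappa\sum_{\substack{\gamma\in\Pi\\ \gamma^{-1}t\in\Gamma}}\ \prod_{\alpha\in\gamma\Phi/\pm1}|\alpha(t)-1|_\ell, \]
where $\kappa>0$ does not depend on $t$. If $k$ is bounded, then $m(t)$ can be computed exactly from the $P_\p$ with $q_\p\ll(\ell\log N)^{O(1)}$, in time $(\ell\log N)^{O(1)}$.
\end{lem}

\begin{proof}
Let $B$ be the set of $u\in T(\Z_\ell)$ with $u\equiv t\bmod\ell^k$. All its points are regular. Suppose that $g\in\Gamma$ has characteristic polynomial close to $t$, with eigenvalues $u\equiv t$. Then $u\in\sigma T$ for some $\sigma\in S_n$. The basis vectors of the relation lattice of $\sigma T$ take values congruent to $1$ at $t$, so they vanish in $X$ by \eqref{E:separated}. Thus $u\in T$. By \eqref{E:separated} again, each disc of radius $\ell^{-k}$ about a coordinate of $t$ contains only one distinct eigenvalue. That eigenvalue is fixed by Galois, so $u\in B$.

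In particular, a prime of $\cP$ not dividing $\ell$ is generic if its polynomial is close to $t$. So $[K^\circ:K]\,m(t)$ is the proportion of such elements $g$ in $\Gamma$. Each of them is semisimple, and its centralizer is a split maximal torus. By Lemma~\ref{L:unique}, they are exactly the elements of $\Gamma$ that are conjugate under $G_\ell(\Q_\ell)$ to a point of the disjoint union $\bigsqcup_\gamma\gamma^{-1}B$.

Let $\mathcal N$ be the unipotent radical of a Borel subgroup containing $T$, and let $u\in T(\Z_\ell)$ be regular. By the Iwasawa decomposition, every conjugate of $u$ that lies in $\cG(\Z_\ell)$ is conjugate under $\cG(\Z_\ell)$ to an element of $u\mathcal N(\Z_\ell)$. The group $\Gamma$ is normal in $\cG(\Z_\ell)$ and contains $\mathcal N(\Z_\ell)$. So such a conjugate lies in $\Gamma$ if and only if $u$ does. The same decomposition shows that the orbital integral at $u$ of the indicator function of $\cG(\Z_\ell)$ is a constant times
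\[ \int_{\mathcal N(\Q_\ell)}\mathbf 1_{\cG(\Z_\ell)}(vuv^{-1})\,dv=\prod_{\alpha\in\Phi/\pm1}|\alpha(u)-1|_\ell^{-1}. \]
The Jacobian in the Weyl integration formula is $\prod_{\alpha\in\Phi/\pm1}|\alpha(u)-1|_\ell^2$. Hence $m(t)$ is a constant times
\[ \sum_{\gamma\in\Pi}\int_{\Gamma\cap\gamma^{-1}B}\ \prod_{\alpha\in\Phi/\pm1}|\alpha(u)-1|_\ell\,du. \]
The integrand is constant on $\gamma^{-1}B$ by \eqref{E:separated}. Since $\Gamma$ contains the kernel of reduction, it either contains $\gamma^{-1}B$ or is disjoint from it. This proves the formula.

The set of primes in question is defined by a Frobenius condition in an extension of $K$ that has degree at most $H=(3\ell^{nk+1})^{n^2}$ and is unramified outside $N\ell$. So $m(t)$ is rational, with denominator at most $H$. By \eqref{E:cheb}, the observed proportion among the primes of norm at most $C_3(\ell\log N)^{C_3}$ is within $1/(3H^2)$ of $m(t)$, if $C_3$ is large. This determines $m(t)$.
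\end{proof}

\subsection{Separating root systems by flags}
Let $R$ be the set of lines in $X\otimes\Q$ whose orthogonal reflections lie in $\Pi$. These reflections generate a Weyl group. A \defi{subsystem} is a subset of $R$ that is stable under its own reflections. Since we work with lines, we do not distinguish types $B$ and $C$ here. A \defi{flag} $F$ is a chain $0=F_0\subset F_1\subset\dots\subset F_r=X\otimes\Q$ with $\dim F_j=j$. For a subsystem $\Lambda$, let $n_j(\Lambda,F)$ be the number of its lines that lie in $F_j$ but not in $F_{j-1}$.

\begin{lem}\label{L:flag}
For every subsystem $\Lambda$ there is a flag $F$ such that no other subsystem $\Lambda'$ has $n_j(\Lambda',F)=n_j(\Lambda,F)$ for all $j$.
\end{lem}

\begin{proof}
In each irreducible component of $\Lambda$, choose a chain of irreducible parabolic subsystems as in Table~\ref{tab:chains}. The last column gives the size $o$ of the smallest orbit of the Weyl group of the component on the nonzero vectors of its span. In every row, each step of the chain adds fewer than $o$ lines.

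\begin{table}[h]
\begin{tabular}{|c|l|c|c|}
\hline
Type & Chain & Largest step & $o$\\ \hline
$A_m$ & $A_1\subset A_2\subset\dots\subset A_m$ & $m$ & $m+1$\\
$B_m$, $m\ge2$ & $A_1\subset B_2\subset\dots\subset B_m$ & $2m-1$ & $2m$\\
$D_m$, $m\ge4$ & $A_1\subset A_2\subset A_3\subset D_4\subset\dots\subset D_m$ & $2m-2$ & $2m$\\
$G_2$ & $A_1\subset G_2$ & $5$ & $6$\\
$F_4$ & $A_1\subset B_2\subset B_3\subset F_4$ & $15$ & $24$\\
$E_6$ & the chain for $D_5$, then $E_6$ & $16$ & $27$\\
$E_7$ & the chain for $E_6$, then $E_7$ & $27$ & $56$\\
$E_8$ & the chain for $E_7$, then $E_8$ & $57$ & $240$\\ \hline
\end{tabular}
\vspace{3pt}
\caption{Chains of parabolic subsystems.}\label{tab:chains}
\end{table}

Order the components by decreasing $o$, and run through their chains one after another. The cumulative spans form the beginning of a flag, which we complete arbitrarily. Suppose that $\Lambda'$ has the same numbers $n_j$ as $\Lambda$. We show by induction on $j$ that $\Lambda'$ and $\Lambda$ have the same lines in $F_j$. This is clear when $n_j=0$.

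Otherwise, the $j$th step enlarges a term $\Theta_0$ of some chain to the next term $\Theta$, where $\Theta_0$ is empty at the start of a chain. Let $U_0\subset U$ be their spans. Then $F_j$ is the orthogonal sum of $U$ and the spans of the earlier components. Take a line of $\Lambda'$ in $F_j$ that is not in $F_{j-1}$. Suppose that it is not orthogonal to some earlier component. The Weyl group of that component fixes the projection to $F_{j-1}^\perp$, so the orbit of the line has at least $o$ elements. All of them are lines of $\Lambda'$ counted by $n_j$, and $o>n_j$ by our ordering. This is a contradiction.

So the lines of $\Lambda'$ in $U$ form a subsystem $\Theta'$ with $|\Theta'|=|\Theta|$, whose lines in $U_0$ are those of $\Theta_0$. We must show that $\Theta'=\Theta$. Let $R_U$ be the set of lines of $R$ in $U$. The claim is clear if $R_U=\Theta$. It also holds if $\dim U=2$, because the lines of a planar subsystem are equally spaced.

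In the remaining cases, $\Theta$ is a proper irreducible subsystem of full rank in $R_U$. By the classification of reflection subgroups \cite{DPR}, the possibilities are those of Table~\ref{tab:orbits}, where $D_3=A_3$. The table lists the sizes of the orbits of the Weyl group of $\Theta_0$ on the lines of $R_U$ outside $U_0$, as read from the standard coordinates.

\begin{table}[h]
\begin{tabular}{|c|c|c|l|}
\hline
$\Theta_0\subset\Theta$ & $R_U$ & $|\Theta|-|\Theta_0|$ & Orbit sizes\\ \hline
$A_2\subset A_3$ & $B_3$ & $3$ & $3,3$\\
$A_3\subset D_4$ & $B_4$ & $6$ & $1,6$ or $4,6$\\
$D_{m-1}\subset D_m$, $m\ge5$ & $B_m$ & $2m-2$ & $1,2m-2$\\
$A_3\subset D_4$ & $F_4$ & $6$ & $1,4,4,6$\\
$B_3\subset B_4$ & $F_4$ & $7$ & $1,6,8$\\
$A_6\subset A_7$ & $E_7$ & $7$ & $7,35$\\
$A_7\subset A_8$ & $E_8$ & $8$ & $8,28,56$\\
$D_7\subset D_8$ & $E_8$ & $14$ & $14,64$\\ \hline
\end{tabular}
\vspace{3pt}
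\caption{Proper irreducible subsystems of full rank at least $3$.}\label{tab:orbits}
\end{table}

The set $\Theta'\smallsetminus\Theta_0$ is a union of these orbits. In every row but the first, only one union has the required size. In the first row, $\Theta_0$ consists of the lines through $e_i-e_j$, and the two orbits consist of the lines through $e_i+e_j$ and through $e_i$. The second orbit does not form a subsystem with $\Theta_0$. Hence $\Theta'=\Theta$ in all cases.
\end{proof}

\subsection{Testing a candidate}
Let $\Psi$ be a candidate. Since $\langle\alpha,\alpha^\vee\rangle=2$, each root is either primitive in $X$ or twice a primitive vector. A root in $2X$ pairs evenly with every coroot. So $\Psi\cap2X$ consists of the long roots of some components of type $C_m$, where $m\ge1$. Put
\[ \varepsilon=\prod_{\alpha\in(\Psi\cap2X)/\pm1}\alpha^\vee(-1)\in T(\Z). \]
In such a component the roots are $\pm e_i\pm e_j$ and $\pm2e_i$, and $e_i(\varepsilon)=-1$ for all $i$. Therefore
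\begin{equation}\label{E:epsilon}
\alpha(\varepsilon)=1\ \text{ for }\alpha\in\Psi,\qquad(\alpha/2)(\varepsilon)=-1\ \text{ for }\alpha\in\Psi\cap2X.
\end{equation}

Fix a flag $F$ as in Lemma~\ref{L:flag} for the lines of $\Psi$. Fix cocharacters $\xi_1,\dots,\xi_r$ of $T$ such that $\xi_j$ vanishes on $F_{j-1}$ but not on $F_j$. These choices do not depend on $\ell$, so we may assume that $\ell_0$ exceeds every $|\langle\lambda,\xi_j\rangle|$ with $\lambda\in\Omega$. Put $h=n^2+1$ and $k=rh+1$. For integers $k_j$ with $(r-j)h<k_j\le(r-j+1)h$, consider the point
\[ t=\varepsilon\prod_{j=1}^r\xi_j(1+\ell^{k_j}). \]
Let $\lambda\in\Omega$ lie in $F_j$ but not in $F_{j-1}$. Since $k_1>\dots>k_r$, the valuation of $\lambda(t)-1$ is $k_j$ if $\lambda(\varepsilon)=1$, and it is $0$ if $\lambda(\varepsilon)=-1$. In particular, \eqref{E:separated} holds.

For $\gamma\in\Pi$, let $\Lambda_\gamma$ be the set of lines of the roots $\alpha\in\gamma\Phi$ with $\alpha(\varepsilon)=1$. It is a subsystem. As $t\equiv\varepsilon\bmod\ell$, Lemma~\ref{L:density} gives $m(t)=Q_\Psi(\ell^{-k_1},\dots,\ell^{-k_r})$, where
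\begin{equation}\label{E:Q}
Q_\Psi(z_1,\dots,z_r)=\kappa\sum_{\substack{\gamma\in\Pi\\ \gamma^{-1}\varepsilon\in\Gamma}}\ \prod_{j=1}^rz_j^{\,n_j(\Lambda_\gamma,F)}.
\end{equation}
This polynomial has degree less than $h$ in each variable, and each $k_j$ takes $h$ values. So the numbers $m(t)$ determine it.

\begin{test}\label{Test}
Given a candidate $\Psi$, compute $m(t)$ at the $h^r$ points above, and find $Q_\Psi$ by interpolation. The candidate \defi{passes} if the monomial $\prod_jz_j^{n_j(\Lambda,F)}$ occurs in $Q_\Psi$, where $\Lambda$ is the set of lines of $\Psi$.
\end{test}

\begin{proof}[Proof of Theorem~\ref{T:main}\eqref{main2}]
First take $\Psi=\Phi$. Then $\varepsilon$ is a product of values of coroots, so it lies in $\Gamma$. By \eqref{E:epsilon}, the term $\gamma=1$ of \eqref{E:Q} is the required monomial. All terms are positive, so $\Phi$ passes.

Now let $\Psi$ be the candidate that the algorithm returns. Since it passes, Lemma~\ref{L:flag} shows that its set of lines is $\Lambda_\gamma$ for some $\gamma$. As $|\Psi|\ge|\Phi|$, every root of $\gamma\Phi$ is trivial on $\varepsilon$, and $\gamma\Phi$ has the same lines as $\Psi$. Let $\alpha\in\Psi\cap2X$. The roots of $\gamma\Phi$ on its line are $\pm\alpha$ or $\pm\alpha/2$, and \eqref{E:epsilon} excludes the second case. Hence $\Psi\cap2X\subset\gamma\Phi\cap2X$, and the choice of $\Psi$ forces equality. The remaining roots of both systems are primitive, so $\Psi=\gamma\Phi$.

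The algorithm computes a bounded number of densities, with $k$ bounded. Lemma~\ref{L:density} and the bound on $\ell$ give the stated bounds on the primes used and on the running time.
\end{proof}

\section{Applications to varieties}\label{S:apps}

\begin{proof}[Proof of Theorem~\ref{T:varieties}]
Consider the universal family over the affine space of coefficients. By generic flatness and Noetherian induction, this space is a finite union of pieces $\{f_1=\dots=f_a=0,\ f\ne0\}$ over $\Q$, on each of which the family is smooth or has no smooth fiber. We may take $f$ and the $f_i$ to have integer coefficients. The smooth families spread out over $\Z[1/N_0]$ for some $N_0$. All these data depend only on $M$ and $D$.

Evaluate $f$ at the coefficients of $Y$, for a piece that contains them, and put $N=3N_0|f|$. The given equations define a smooth projective scheme over $\Z[1/N]$, and $\log N$ is at most a constant times the length of the input. The Betti numbers are bounded in terms of $M$ and $D$. For $p\nmid N$, the zeta function of the reduction is therefore determined by point counts over extensions of $\F_p$ of bounded degree. The absolute values of its zeros and poles single out $P_p$ \cite{Deligne}. This takes time $p^{O(1)}$, so \eqref{var1} follows from Theorem~\ref{T:main}.

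Let $w=2j$. The dimension in \eqref{var2} is that of the largest subspace of $\Q_\ell^n$ on which an open subgroup acts through $\cyc^j$. We have $(\det\rho_\ell)^2=\cyc^{2jn}$, and open subgroups of $\Gamma_\ell$ are Zariski dense in $G_\ell$. So this subspace is the sum of the lines on which $G_\ell$ acts by a character $\chi$ with $n\chi=\chi_1+\dots+\chi_n$. The Weyl character formula gives its dimension in terms of the root datum and the weights. Under the hypothesis of \eqref{var3}, this dimension for $j=1$ is the Picard number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:abelian}]
The rational Tate modules of $A$ are semisimple \cite{Faltings83} and form a compatible system of weight $1$. Every $G_\ell$ lies in the split group $\GSp_{2g}$, and one of them equals it. So the prime $\ell$ of Theorem~\ref{T:main}\eqref{main1} has $G_\ell=\GSp_{2g}$. By maximality, $\Gamma_\ell$ contains the symplectic group of a lattice that is self-dual up to a scalar. The only lattices stable under this group are the multiples of that lattice, and $T_\ell A$ is one of them. This proves the first claim.

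The Weyl group of $\GSp_{2g}$ contains an element that permutes the $2g$ weights in a single cycle. By Proposition~\ref{P:small}, there is thus a generic prime $\p$ of norm at most $C_1(\log N)^{C_1}$ for which $P_\p$ is irreducible. Since $\p$ is generic, no ratio of two distinct roots of $P_\p$ is a root of unity. Every power of Frobenius therefore has irreducible characteristic polynomial, and the reduction at $\p$ is absolutely simple.
\end{proof}

\end{document}
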